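# Generic deformations of colon ideals, and residual intersections of ideals with sliding depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak a\subseteq I$ be ideals of a Noetherian local ring and $J=\mathfrak a:I$. We prove that the generic residual of $I$ is a deformation of $J$ whenever $J$ contains a nonzerodivisor on the positive Koszul homology of $\mathfrak a$. This contains the deformation theorems of Hassanzadeh and Vasconcellos and covers all residual intersections of ideals with sliding depth. We deduce that these residual intersections are Cohen–Macaulay and equal to their Kitt ideals. This answers a question of Huneke and Ulrich and proves a conjecture of Hassanzadeh and Naéliton. We also prove a converse in small deviation and give counterexamples showing that the numerical ranges are sharp.

## 1. Introduction

### Setting

Throughout, $(R,\mathfrak m)$ is a Noetherian local ring and $I=(\mathbf f)=(f_1,\dots,f_r)$ is a proper ideal of grade $g$. We fix $\mathfrak a=(\mathbf a)=(a_1,\dots,a_s)\subseteq I$ and put $J=\mathfrak a:I$. Sequences are row vectors. We write $H_q(\cdot)$ and $H^i(\cdot)$ for Koszul homology and cohomology, so $H^i(\mathbf f)\cong H_{r-i}(\mathbf f)$.

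The ideal $J$ is an *$s$-residual intersection* of $I$ if $J\ne R$ and $\operatorname{grade}J\ge s$. It is *geometric* if also $\operatorname{grade}(I+J)\ge s+1$.

Let $X$ be an $r\times s$ matrix of variables, and set
$$S=R[X]_{(\mathfrak m,X)},\qquad \mathbf a'=\mathbf a+\mathbf fX,\qquad \mathfrak a'=(\mathbf a'),\qquad J'=\mathfrak a':_SIS .$$
If $\mathbf a=\mathbf fc$ and $U=X+c$, then $\mathbf a'=\mathbf fU$. Thus $J'$ is the generic $s$-residual $\mathrm R(s,\mathbf f)$ of [HV], localized at $(\mathfrak m,U-c)$. We say that **$J'$ deforms $J$** if $X$ is a regular sequence on $S/J'$ and the image of $J'$ in $S/(X)=R$ is $J$.

We recall three conditions on $I$, for $R$ Cohen–Macaulay of dimension $d$.

- $I$ satisfies $\mathrm{SD}_k$ if $\operatorname{depth}H_q(\mathbf f)\ge\min\{d-g,\ d-r+q+k\}$ for all $q$. *Sliding depth* means $\mathrm{SD}_0$, that is, $\operatorname{depth}H^i(\mathbf f)\ge d-i$ for all $i$.
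- $I$ satisfies $G_t$ if $\mu(I_{\mathfrak p})\le\operatorname{ht}\mathfrak p$ for all primes $\mathfrak p\supseteq I$ of height less than $t$.
- $I$ is *weakly $t$-residually $S_2$* if $R/L$ satisfies $S_2$ for every geometric $i$-residual intersection $L$ of $I$ with $g\le i\le t$.

Finally, put $\zeta_j=\sum_ic_{ij}e_i\in K_1(\mathbf f)$. The ideal $\operatorname{Kitt}(\mathfrak a,I)$ of $R\cong K_r(\mathbf f)$ is generated by the products $\zeta_{j_1}\cdots\zeta_{j_p}z$, where $z$ is a Koszul cycle of degree $r-p$. By [BoH], it is independent of all choices, is contained in $J$, and equals the "disguised residual intersection" of [HN].

### Best previously known results

In this subsection $R$ is Cohen–Macaulay and $J$ is an $s$-residual intersection.

*Deformation.* After work of Huneke and Ulrich [HU1, HU3], Hassanzadeh and Vasconcellos [HV, Corollaries 4.8 and 4.9] proved that $J'$ deforms $J$ in each of three cases:

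- $s\le g+1$;
- $I$ satisfies $\mathrm{SD}_1$;
- $I$ satisfies $G_s$, is weakly $(s-2)$-residually $S_2$, and satisfies a further depth condition $\mathrm{SDC}_1$ on its Koszul cycles.

For $s=g+2$, $R$ Gorenstein and $I^{\mathrm{unm}}$ Cohen–Macaulay, they obtain a deformation of $\operatorname{Kitt}(\mathfrak a,I)$, but not of $J$.

*Cohen–Macaulayness.* Huneke and Ulrich [HU2, Question 5.7] asked whether $R/J$ is Cohen–Macaulay whenever $I$ has sliding depth. The results of [Hu, HVV] assume $G_s$. Hassanzadeh [H1] gave a positive answer when $I/\mathfrak a$ is locally cyclic in height $s$. Chardin, Naéliton and Tran [CNT] gave one under $\mathrm{SD}_1$. The sliding depth case is recorded in [H2] as the last unsolved part of the question.

*Generators.* Hassanzadeh and Naéliton [HN, Conjecture 5.9] conjectured that $J=\operatorname{Kitt}(\mathfrak a,I)$ under sliding depth. This is known under $\mathrm{SD}_1$ and for $s\le g+1$ [BoH]. It is also known for $G_s$ ideals that are weakly $(s-2)$-residually $S_2$ [T].

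The condition $\mathrm{SD}_1$ is strictly stronger than sliding depth. For example, if $r=g+1$, then $\mathrm{SD}_1$ forces $R/I$ to be Cohen–Macaulay, while sliding depth only requires $\operatorname{depth}R/I\ge d-g-1$.

### New results

Consider the following two conditions:
$$0:_{H_q(\mathbf a)}J=0\quad\text{for all }q\ge1,\tag{T}$$
$$\operatorname{grade}(J,H^i(\mathbf f))\ge s-i\quad\text{for all }i<s.\tag{D}$$

**Theorem A.** *Let $R$ be any Noetherian local ring, and assume* (T). *Then $J'$ deforms $J$, and $X$ is also regular on $S/\mathfrak a'$. Moreover $J=\operatorname{Kitt}(\mathfrak a,I)$ and $J'=\operatorname{Kitt}(\mathfrak a',IS)$.*

**Theorem B.** *Let $J$ be an $s$-residual intersection of $I$. Then* (T) *holds, and hence Theorem A applies, in each of the following cases.*

1. *Condition* (D) *holds. This is so whenever:*
   - (a) *$s\le g+1$; or*
   - (b) *$R$ is Cohen–Macaulay, $s=g+2$, and $R/((\boldsymbol\alpha):I)$ satisfies $S_2$ for some maximal regular sequence $\boldsymbol\alpha$ in $I$ (for example, $R$ is Gorenstein and $R/I^{\mathrm{unm}}$ is Cohen–Macaulay); or*
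   - (c) *$R$ is Cohen–Macaulay and $I$ has sliding depth.*
2. *$R$ is Cohen–Macaulay, and $I$ satisfies $G_{s-1}$ and is weakly $(s-2)$-residually $S_2$.*

This improves each of the three cases of [HV]. The first no longer needs $R$ to be Cohen–Macaulay. In the second, $\mathrm{SD}_1$ becomes $\mathrm{SD}_0$. In the third, $\mathrm{SDC}_1$ is removed and $G_s$ becomes $G_{s-1}$.

Case 1(c) proves the Hassanzadeh–Naéliton conjecture. The same method answers the Huneke–Ulrich question.

**Theorem C.** *Let $R$ be Cohen–Macaulay of dimension $d$, let $I$ have sliding depth, and let $J=\mathfrak a:I$ be any $s$-residual intersection. Then $R/J$ is Cohen–Macaulay of dimension $d-s$, $\operatorname{depth}R/\mathfrak a=d-s$, and $\mu(\mathfrak a)=s$.*

In small deviation our conditions are also necessary.

**Theorem D.** *Let $J$ be an $s$-residual intersection of $I$. Assume that $\mu(I)\le g+1$, or that $\mu(I)=g+2$ and $\operatorname{grade}(J,R/I)\ge s-g-1$. Then*
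$$J'\text{ deforms }J\iff X\text{ is regular on }S/J'\iff(\mathrm D)\iff(\mathrm T).$$

We do not claim necessity in general. Section 6 shows that deformation can fail in regular rings for $s=g+2$, and for $s=g+3$ with $R/I$ Cohen–Macaulay. So the ranges in 1(a) and 1(b) are sharp.

## 2. Koszul cohomology

All modules are finitely generated. We put $\operatorname{grade}(\mathfrak b,M)=\infty$ if $\mathfrak bM=M$, and we regard every sequence as regular on the zero module. We freely use the depth lemma and the standard facts on Koszul complexes in [BrH, Chapter 1]. One such fact is that, for $y\in\mathfrak m$,
$$\operatorname{grade}(\mathfrak b+(y),M)\le\operatorname{grade}(\mathfrak b,M)+1.\tag{2.1}$$

Let $K^\bullet(\mathbf y)$ be the cohomological Koszul complex of a sequence $\mathbf y$. Let $B^i(\mathbf y)$ be its coboundaries, and put $C^i(\mathbf y)=K^i(\mathbf y)/B^i(\mathbf y)$. For $h\in R$, the projection $K^\bullet(\mathbf y,h)\to K^\bullet(\mathbf y)$ gives exact sequences
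$$0\to H^{i-1}(\mathbf y)/hH^{i-1}(\mathbf y)\to H^i(\mathbf y,h)\to 0:_{H^i(\mathbf y)}h\to0.\tag{2.2}$$

If $\mathbf a=\mathbf fc$, a change of basis identifies $K^\bullet(\mathbf a,\mathbf f)$ with $K^\bullet(\mathbf 0,\mathbf f)$. Hence
$$H^i(\mathbf a,\mathbf f)\cong\bigoplus_{j\ge0}H^{i-j}(\mathbf f)^{\binom sj},\tag{2.3}$$
compatibly with base change. In particular, a condition of the form "$\operatorname{grade}(\mathfrak b,H^i(\mathbf f))\ge t-i$ for all $i$" does not depend on the generators of $I$. Condition (D) is of this form.

**Lemma 2.1.** *Let $\mathfrak b$ be an ideal of grade at least $t$, and let $(\mathbf y)$ have grade $\gamma$. Write $H^i=H^i(\mathbf y)$ and $C^i=C^i(\mathbf y)$.*

1. *$\operatorname{grade}(\mathfrak b,C^i)\ge t-i$ for $i\le\gamma$.*
2. *$\operatorname{grade}(\mathfrak b,H^i)\ge t-i$ for all $i$ if and only if $\operatorname{grade}(\mathfrak b,C^i)\ge t-i$ for all $i$.*
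3. *The conditions in (2) hold if $t\le\gamma+1$. They also hold if $t=\gamma+2$ and $\operatorname{grade}(\mathfrak b,H^{\gamma+1})\ge1$.*

*Proof.* For $i\le\gamma$, the complex $0\to K^0\to\dots\to K^i$ is a free resolution of $C^i$. This gives (1).

For $i\ge0$ consider the exact sequences
$$0\to B^{i+1}\to K^{i+1}\to C^{i+1}\to0,\qquad 0\to H^i\to C^i\to B^{i+1}\to0.$$
Suppose $\operatorname{grade}(\mathfrak b,C^{i+1})\ge t-i-1$. The first sequence gives $\operatorname{grade}(\mathfrak b,B^{i+1})\ge t-i$. The second then shows that $\operatorname{grade}(\mathfrak b,H^i)\ge t-i$ if and only if $\operatorname{grade}(\mathfrak b,C^i)\ge t-i$.

The supposition is vacuous for $i\ge t-1$, so (2) follows by descending induction. Part (3) follows from (1) and the case $i=t-1$. ∎

Since $IJ\subseteq\mathfrak a$, we also have, for any module $M$:
$$\text{if }\mathfrak aM=0\text{ and }0:_MJ=0,\text{ then }IM=0.\tag{2.4}$$

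## 3. The deformation theorem

The relevance of the condition $IH_q(\mathbf a)=0$ to residual intersections was observed in [HN]. The key point here is that the stronger condition (T) lifts *every element of $J$* to a Koszul cohomology class of $I$.

**Proposition 3.1.** *Assume* (T). *The projection $H^i(\mathbf a,\mathbf f)\to H^i(\mathbf a)$ is surjective for $i<s$. For $i=s$, its image in $H^s(\mathbf a)=R/\mathfrak a$ is $J/\mathfrak a$.*

*Proof.* Put $H^i_k=H^i(\mathbf a,f_1,\dots,f_k)$. All these modules are killed by $\mathfrak a$.

We first show by induction on $k$ that $0:_{H^i_k}J=0$ for all $i<s$. For $k=0$ this is (T). Suppose it holds for $k-1$. Then $IH^i_{k-1}=0$ for $i<s$, by (2.4). So (2.2) becomes
$$0\to H^{i-1}_{k-1}\to H^i_k\to H^i_{k-1}\to0\qquad(i<s).$$
This completes the induction and proves the first assertion.

In degree $s$, (2.2) reads
$$0\to H^{s-1}_{k-1}\to H^s_k\to0:_{H^s_{k-1}}f_k\to0.$$
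Let $u\in H^s_{k-1}$ be killed by $I$, and lift it to $v\in H^s_k$. Then $Iv$ lies in the submodule $H^{s-1}_{k-1}$, and $J(Iv)\subseteq\mathfrak av=0$. No nonzero element of $H^{s-1}_{k-1}$ is killed by $J$, so $Iv=0$.

Thus $0:_{H^s_k}I\to0:_{H^s_{k-1}}I$ is surjective for every $k$. The composite of these maps is a surjection from $0:_{H^s_r}I=H^s(\mathbf a,\mathbf f)$ onto $0:_{R/\mathfrak a}I=J/\mathfrak a$. ∎

The next lemma is the usual criterion for flatness by lifting relations.

**Lemma 3.2.** *Let $\varphi:E\to F$ be a map of modules over a Noetherian local ring, and let $\mathbf x$ be an $F$-regular sequence in the maximal ideal. Suppose that $\ker\varphi$ maps onto the kernel of $E/\mathbf xE\to F/\mathbf xF$. Then $\mathbf x$ is regular on $\operatorname{coker}\varphi$ and on $\operatorname{im}\varphi$.*

*Proof.* Put $B=\operatorname{im}\varphi$ and $C=\operatorname{coker}\varphi$. The hypothesis says that $B/\mathbf xB\to F/\mathbf xF$ is injective. Since $H_1(\mathbf x;F)=0$, we get $H_1(\mathbf x;C)=0$, so $\mathbf x$ is $C$-regular. Then $H_1(\mathbf x;B)\cong H_2(\mathbf x;C)=0$, so $\mathbf x$ is $B$-regular. ∎

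We now prove a version of Theorem A in which $R$ and $I$ may also vary.

**Theorem 3.3.** *Let $\tilde R$ be a Noetherian local ring and $\mathbf x$ a regular sequence with $\tilde R/(\mathbf x)=R$. Let $\tilde{\mathbf f}$ lift $\mathbf f$, put $\tilde I=(\tilde{\mathbf f})$, and let $\tilde{\mathbf a}$ be any lift of $\mathbf a$ to $\tilde I$. Put $\tilde{\mathfrak a}=(\tilde{\mathbf a})$ and $\tilde J=\tilde{\mathfrak a}:\tilde I$. Assume* (T) *in $R$.*

1. *If $H^i(\tilde{\mathbf f})\to H^i(\mathbf f)$ is surjective for all $i\le s-1$, then $\mathbf x$ is regular on $\tilde R/\tilde{\mathfrak a}$.*
2. *If it is surjective for all $i\le s$, then $\tilde JR=J$, the sequence $\mathbf x$ is regular on $\tilde R/\tilde J$, and $\tilde J=\operatorname{Kitt}(\tilde{\mathfrak a},\tilde I)$.*

*Proof.* Consider the commutative square
$$\begin{array}{ccc}H^i(\tilde{\mathbf a},\tilde{\mathbf f})&\longrightarrow&H^i(\tilde{\mathbf a})\\ \downarrow&&\downarrow\\ H^i(\mathbf a,\mathbf f)&\longrightarrow&H^i(\mathbf a).\end{array}$$

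(1) Take $i=s-1$. The left map is surjective by (2.3), and the bottom map is surjective by Proposition 3.1. Hence so is the right map, which is $H_1(\tilde{\mathbf a})\to H_1(\mathbf a)$. Koszul boundaries always lift, so every syzygy of $\mathbf a$ lifts to a syzygy of $\tilde{\mathbf a}$. Now apply Lemma 3.2 to $\tilde{\mathbf a}:\tilde R^s\to\tilde R$.

(2) Take $i=s$, and write the image of the top map as $\tilde L/\tilde{\mathfrak a}$. Since $\tilde I$ kills $H^s(\tilde{\mathbf a},\tilde{\mathbf f})$, we have $\tilde L\subseteq\tilde J$. The left map is surjective, so Proposition 3.1 gives $\tilde LR=J$. Clearly $\tilde JR\subseteq J$, and therefore $\tilde JR=J$.

The map $\tilde{\mathbf f}:\tilde R\to(\tilde R/\tilde{\mathfrak a})^r$ has kernel $\tilde J$, and its reduction modulo $\mathbf x$ has kernel $J$. By (1) and Lemma 3.2, $\mathbf x$ is regular on its image $\tilde R/\tilde J$. Consequently $\tilde J\cap(\mathbf x)=(\mathbf x)\tilde J$. Thus $\tilde J=\tilde L+(\mathbf x)\tilde J$, and $\tilde J=\tilde L$ by Nakayama's lemma.

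Finally, compute the Kitt ideal from the generators $(\tilde{\mathbf a},\tilde{\mathbf f})$ of $\tilde I$, taking $\zeta_j=e_j$. By self-duality of the Koszul complex, $\tilde L$ consists of the coefficients of $e_{s+1}\cdots e_{s+r}$ in the cycles $z$ of $K_r(\tilde{\mathbf a},\tilde{\mathbf f})$. Up to sign, these are the products $\zeta_1\cdots\zeta_sz$. Hence $\tilde L\subseteq\operatorname{Kitt}(\tilde{\mathfrak a},\tilde I)\subseteq\tilde J=\tilde L$. ∎

**Proof of Theorem A.** Apply Theorem 3.3 with $\tilde R=S$, $\mathbf x=X$, $\tilde{\mathbf f}=\mathbf f$ and $\tilde{\mathbf a}=\mathbf a'$. The maps $H^i(\mathbf f;S)\to H^i(\mathbf f;R)$ are surjective because $R\to S\to R$ is the identity. The equality $J=\operatorname{Kitt}(\mathfrak a,I)$ is the case of the empty sequence $\mathbf x$. ∎

Combined with Theorem B, the next corollary proves the Hilbert series conjecture listed in [HN, CNT] for ideals with sliding depth. It was known under $\mathrm{SD}_1$ [CNT].

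**Corollary 3.4.** *Let $A$ be a Noetherian positively graded algebra over a field $\kappa=A_0$, and let $I$ be a proper homogeneous ideal. Let $\mathbf a,\mathbf b$ be sequences of $s$ forms in $I$ with $\deg a_j=\deg b_j$. If both satisfy* (T) *at the irrelevant maximal ideal, then $A/((\mathbf a):I)$ and $A/((\mathbf b):I)$ have the same Hilbert series.*

*Proof.* Let $t$ be a variable of degree $0$, and put $M=A[t]/\big(((1-t)\mathbf a+t\mathbf b):IA[t]\big)$. By Theorem 3.3, the graded $A$-modules $0:_Mt$ and $\ker\big(M/tM\to A/((\mathbf a):I)\big)$ vanish at the irrelevant ideal, so they are zero. Hence
$$\dim_\kappa[A/((\mathbf a):I)]_n=\operatorname{rank}_{\kappa[t]}M_n.$$
The same argument at $t=1$ gives the same value for $\mathbf b$. ∎

## 4. Proof of Theorem B

### Case 1

The next argument transfers depth from $I$ to $\mathfrak a$. A related transfer is proved in [HN] for Cohen–Macaulay rings, assuming sliding depth and $\operatorname{depth}R/I\ge d-s$.

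**Proposition 4.1.** *If $\operatorname{grade}J\ge s$, then* (D) *implies* (T).

*Proof.* We show by descending induction on $k$ that
$$\operatorname{grade}\big(J,H^i(\mathbf a,f_1,\dots,f_k)\big)\ge s-i\quad\text{for all }i<s.$$
For $k=r$ this follows from (D) and (2.3). For $k=0$ it implies (T).

Assume it for some $k\ge1$, and put $\mathbf y=(\mathbf a,f_1,\dots,f_{k-1})$ and $h=f_k$. The ideal $(\mathbf y)R_h$ contains $JR_h$, so it has grade at least $s$. Hence $H^i(\mathbf y)$ is killed by a power of $h$ for $i<s$.

We prove $\operatorname{grade}(J,H^i(\mathbf y))\ge s-i$ by ascending induction on $i<s$, starting from $H^{-1}(\mathbf y)=0$. Suppose $\operatorname{grade}(J,H^{i-1}(\mathbf y))\ge s-i+1$. By (2.4), $h$ kills $H^{i-1}(\mathbf y)$. So (2.2) reads
$$0\to H^{i-1}(\mathbf y)\to H^i(\mathbf y,h)\to N\to0,\qquad N=0:_{H^i(\mathbf y)}h.$$
The depth lemma gives $\operatorname{grade}(J,N)\ge s-i\ge1$.

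The module $0:_{H^i(\mathbf y)}J$ therefore meets $N$ trivially. So $h$ is both injective and nilpotent on it, and it is zero. By (2.4), $h$ kills $H^i(\mathbf y)$. Thus $H^i(\mathbf y)=N$, which has the required grade. ∎

**Lemma 4.2.** *Let $R$ be Cohen–Macaulay of dimension $d$ and $\operatorname{grade}J\ge s$. If $\operatorname{depth}C^i(\mathbf f)\ge d-i$ for all $i<s$, then* (D) *and* (T) *hold.*

*Proof.* We may assume $J\ne R$. Applying (2.1) to a system of parameters of $R/J$ gives, for $i<s$,
$$\operatorname{grade}(J,C^i(\mathbf f))\ge\operatorname{depth}C^i(\mathbf f)-\dim R/J\ge s-i.$$
Now use Lemma 2.1(2) and Proposition 4.1. ∎

It remains to check (D) in cases (a)–(c).

**(a)** This is Lemma 2.1(3).

**(c)** By Lemma 2.1(2) with $\mathfrak b=\mathfrak m$ and $t=d$, sliding depth is equivalent to $\operatorname{depth}C^i(\mathbf f)\ge d-i$ for all $i$. Apply Lemma 4.2.

**(b)** Put $\bar R=R/(\boldsymbol\alpha)$ and $L=(\boldsymbol\alpha):I$. There is an exact sequence
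$$0\to R/L\xrightarrow{\ \mathbf f\ }\bar R^{\,r}\to C^1(\mathbf f;\bar R)\to0.$$
All associated primes of $R/L$ have height $g$, and $\operatorname{ht}J\ge g+2$. So $S_2$ gives $\operatorname{grade}(J,R/L)\ge2$. Also $\operatorname{grade}(J,\bar R)\ge2$.

Hence $J$ has positive grade on $C^1(\mathbf f;\bar R)$, and so on its submodule $H^1(\mathbf f;\bar R)\cong H^{g+1}(\boldsymbol\alpha,\mathbf f)$. Lemma 2.1(3) gives (D).

If $R$ is Gorenstein and $R/I^{\mathrm{unm}}$ is Cohen–Macaulay, then $L=(\boldsymbol\alpha):I^{\mathrm{unm}}$, and $R/L$ is zero or Cohen–Macaulay by [PS]. This justifies the example in (b).

### Case 2

Lemma 4.3 and Step 1 below adapt standard arguments from [AN, Hu, U, CEU]. We include proofs because we assume only $G_{s-1}$ and allow a finite residue field.

**Lemma 4.3.** *Suppose that $\operatorname{ht}J\ge s$ and $I$ satisfies $G_{s-1}$. Then $\mathfrak a$ has generators $a_1,\dots,a_s$ such that $\mathfrak a_i=(a_1,\dots,a_i)$ and $J_i=\mathfrak a_i:I$ satisfy*
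$$\operatorname{ht}J_i\ge i\quad(0\le i\le s-1),\qquad\operatorname{ht}(I+J_i)\ge i+1\quad(0\le i\le s-2).$$

*Proof.* Given a module $N$ and distinct primes $\mathfrak p_1,\dots,\mathfrak p_n$ in its support, some $x\in N$ is a minimal generator of every $N_{\mathfrak p_j}$. To see this, let $\mathfrak p_n$ be minimal in the list, and suppose $x$ works for the other primes but not for $\mathfrak p_n$. Replace $x$ by $x+ty$, where $t\in\mathfrak p_1\cdots\mathfrak p_{n-1}\setminus\mathfrak p_n$ and $y$ works for $\mathfrak p_n$.

Note that $\mathfrak a_{\mathfrak p}=I_{\mathfrak p}$ whenever $\operatorname{ht}\mathfrak p<s$. We choose the $a_i$ successively so that $N_i=\mathfrak a/\mathfrak a_i$ satisfies:

- $\mu(N_i)\le s-i$;
- $\mu((N_i)_{\mathfrak p})\le\max\{0,\operatorname{ht}\mathfrak p-i\}$ if $\mathfrak p\supseteq I$ and $\operatorname{ht}\mathfrak p\le s-2$;
- $(N_i)_{\mathfrak p}=0$ if $\mathfrak p\not\supseteq I$ and $\operatorname{ht}\mathfrak p<i$.

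These conditions hold for $i=0$, and they imply the lemma. Assume them for some $i<s$, and consider two kinds of primes in $\operatorname{Supp}N_i$.

The first kind are those giving equality in the second condition. Each is minimal in one of the closed sets $\{\mathfrak q\supseteq I:\mu((N_i)_{\mathfrak q})\ge j\}$ with $1\le j\le s$.

The second kind are the primes $\mathfrak p\not\supseteq I$ of height $i$. Each is minimal in $\operatorname{Supp}N_i$, and $(N_i)_{\mathfrak p}$ is cyclic.

So there are finitely many primes of either kind. Choose $a_{i+1}$ to be a minimal generator of $N_i$ at all of them and at $\mathfrak m$; if $N_i=0$, take $a_{i+1}=0$. The three conditions then hold for $i+1$. ∎

Two generating sequences of $\mathfrak a$ of length $s$ have isomorphic Koszul complexes. So in case 2 we may use the sequence from Lemma 4.3.

Then $R/J_i$ satisfies $S_2$ for $0\le i\le s-2$. For $i\ge g$ this is the hypothesis. For $i<g$, the inclusion $IJ_i\subseteq\mathfrak a_i$ shows that $\mathfrak a_i$ is a complete intersection of height $i$, and so $J_i=\mathfrak a_i$.

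**Step 1.** *For $0\le i\le s-1$, the associated primes of $R/\mathfrak a_i$ have height at most $i$.*

This holds for $i=0$. Assume it for some $i\le s-2$.

Since $R/J_i$ embeds in $(R/\mathfrak a_i)^r$, its associated primes have height exactly $i$. They contain neither $I$ nor $J_{i+1}$, so they do not contain $\mathfrak a_{i+1}$. Hence $a_{i+1}$ is regular on $R/J_i$. By $S_2$, the associated primes of $R/(J_i,a_{i+1})$ have height $i+1$.

The submodule $(I\cap J_i)/\mathfrak a_i$ of $R/\mathfrak a_i$ is killed by $I+J_i$, which has height greater than $i$. So it is zero, and $J_i\cap\mathfrak a_{i+1}=\mathfrak a_i$. The resulting exact sequence
$$0\to J_i/\mathfrak a_i\to R/\mathfrak a_{i+1}\to R/(J_i,a_{i+1})\to0$$
proves the claim for $i+1$.

**Step 2.** *For $0\le i\le s$ and $q\ge1$, the associated primes of $H_q(a_1,\dots,a_i)$ have height less than $i$.*

This is vacuous for $i=0$. Assume it for some $i\le s-1$. Since $\operatorname{ht}J_i\ge i$, (2.4) applied to $\mathfrak a_i$ shows that $I$ kills these modules. So for $q\ge1$ there are exact sequences
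$$0\to H_q(a_1,\dots,a_i)\to H_q(a_1,\dots,a_{i+1})\to H_{q-1}(a_1,\dots,a_i).$$
The claim for $i+1$ follows, using Step 1 when $q=1$.

Since $\operatorname{ht}J\ge s$, Step 2 with $i=s$ gives (T). This proves Theorem B. ∎

## 5. Proof of Theorem C

We apply Theorem 3.3 to $R$ itself, viewed as a deformation of a hypersurface section. Only part of the sliding depth condition is needed.

**Proposition 5.1.** *Let $R$ be Cohen–Macaulay of dimension $d$, and let $\operatorname{grade}J\ge s$, where $J=R$ is allowed. Suppose that $\operatorname{depth}C^i(\mathbf f)\ge d-i$ for all $i\le s+1$. Then*
$$\operatorname{depth}R/\mathfrak a\ge d-s\qquad\text{and}\qquad\operatorname{depth}R/J\ge d-s.$$

*Proof.* We use induction on $d$. There is nothing to prove if $d\le s$, so let $d>s$. By prime avoidance there is $x\in\mathfrak m$ such that:

- $x$ is regular on $R$ and on $C^i(\mathbf f)$ for all $i\le\min\{s+1,d-1\}$;
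- $x$ lies in none of the finitely many primes of height $s$ containing $J$.

Let bars denote images in $\bar R=R/(x)$, and put $J^\flat=\bar{\mathfrak a}:\bar I$. Since $J^\flat\supseteq J\bar R$, we have $\operatorname{grade}J^\flat\ge s$. Also $C^i(\bar{\mathbf f})=C^i(\mathbf f)/xC^i(\mathbf f)$ has depth at least $d-1-i$ for $i\le s+1$. By Lemma 4.2, condition (T) holds in $\bar R$. By induction, $\bar R/\bar{\mathfrak a}$ and $\bar R/J^\flat$ have depth at least $d-1-s$.

The map $H^i(\mathbf f)\to H^i(\bar{\mathbf f})$ is surjective whenever $x$ is regular on $C^{i+1}(\mathbf f)$. Indeed, if $\partial z=xw$, then $w=\partial z'$ for some $z'$, and $z-xz'$ is a cocycle lifting $\bar z$. So this map is surjective for all $i\le s-1$, and also for $i=s$ if $d\ge s+2$.

By Theorem 3.3(1), $x$ is regular on $R/\mathfrak a$. Hence $\operatorname{depth}R/\mathfrak a\ge d-s$.

Since $R/J$ embeds in $(R/\mathfrak a)^r$, the element $x$ is also regular on $R/J$. This finishes the case $d=s+1$. If $d\ge s+2$, Theorem 3.3(2) gives $J\bar R=J^\flat$, and so
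$$\operatorname{depth}R/J=1+\operatorname{depth}\bar R/J^\flat\ge d-s.\qquad∎$$

**Proof of Theorem C.** By Lemma 2.1(2), sliding depth implies the hypothesis of Proposition 5.1. Thus
$$d-s\le\operatorname{depth}R/J\le\dim R/J\le d-s.$$
Since $\operatorname{Ass}R/J\subseteq\operatorname{Ass}R/\mathfrak a$, we have $\operatorname{depth}R/\mathfrak a\le d-s$, and Proposition 5.1 gives equality.

If $\mathfrak a$ were generated by $s-1$ elements, Proposition 5.1 would give $\operatorname{depth}R/J\ge d-s+1$, which is impossible. ∎

## 6. The converse and counterexamples

The property "$X$ is regular on $S/J'$" has the following invariances.

- It passes to $R_{\mathfrak p}$, since $R_{\mathfrak p}[X]_{(\mathfrak p,X)}$ is a localization of $S$.
- It is unchanged if $\mathbf f$ or $\mathbf a$ is multiplied by an invertible matrix, since this amounts to a linear change of the variables $X$.
- It does not depend on the generators of $I$. Adjoining a generator $h=\mathbf f\lambda$ and a row of variables $Y$ replaces $\mathbf a'$ by $\mathbf a+\mathbf f(X+\lambda Y)$. After a linear change of variables, this just adjoins the variables $Y$ to $S/J'$ and localizes.

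**Lemma 6.1.** *Suppose that $J\ne R$, that $r=\mu(I)\le s$, and that $X$ is regular on $S/J'$. Let $V$ be an $r\times(r-1)$ matrix of variables, and put*
$$A=R[V]_{\mathfrak mR[V]},\qquad\mathbf b=\mathbf fV,\qquad L=(\mathbf b):_AIA.$$
*Then $IA=(\mathbf b,f_r)$, and $IA/(\mathbf b)\cong A/L$ is a nonzero module of depth at least $s-r+1$. If $\operatorname{grade}J\ge s$, then $\operatorname{grade}L\ge r-1$.*

*Proof.* The top $(r-1)\times(r-1)$ minor $\Delta$ of $V$ is a unit in $A$, so $IA=(\mathbf b,f_r)$ and $IA/(\mathbf b)\cong A/L$. This module is nonzero because $\mu(IA)=r$.

Write $\mathbf a=\mathbf fc$ and $U=X+c$. After multiplying $\mathbf f$ and $\mathbf a$ by invertible matrices, we may assume that
$$c\equiv E=\begin{pmatrix}1_\rho&0\\0&0\end{pmatrix}\pmod{\mathfrak m}.$$
Here $\rho<r$, because $\mathfrak a\ne I$. So $P=\mathfrak mS+I_r(U)$ is a proper ideal. It is prime because generic determinantal ideals over a field are prime. Put $M=S/J'$.

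*A regular sequence in $P$.* For $0\le j\le s-r$, let $\delta_j$ be the maximal minor of $X+E$ on the columns $1,\dots,\rho,\ \rho+1+j,\dots,r+j$. Then $\delta_j\in P$. Its lowest-degree form in $X$ is
$$\delta_j^*=\det(X_{p,q+j})_{\rho<p,q\le r}.$$

For a diagonal term order, the $\delta_j^*$ are monic with pairwise coprime leading monomials $\prod_pX_{p,p+j}$. So they form a regular sequence in $\mathbb Z[X]$ whose successive quotient rings are free over $\mathbb Z$. They are therefore regular on $(M/(X)M)\otimes_{\mathbb Z}\mathbb Z[X]$.

This module is $\operatorname{gr}_{(X)}M$, because $X$ is $M$-regular [BrH, 1.1.8]. A sequence whose initial forms are regular on $\operatorname{gr}_{(X)}M$ is regular on $M$. Hence $\operatorname{depth}M_P\ge s-r+1$.

*The module $M_P$.* Identify $V$ with the first $r-1$ columns of $U$. Then $\Delta\notin P$. After inverting $\Delta$, subtract suitable combinations of these columns from the others. For $j\ge r$, column $j$ becomes $(0,\dots,0,v_j)^{\mathsf T}$, where $v_j-U_{rj}$ involves none of $U_{rr},\dots,U_{rs}$.

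Let $W$ be the set of entries of $U$ other than $U_{rr},\dots,U_{rs}$. Put $A'=R[W]_{\mathfrak mR[W]}$ and $\mathbf v=(v_r,\dots,v_s)$. Then
$$S_P=A'[\mathbf v]_{(\mathfrak m,\mathbf v)},\qquad\mathfrak a'S_P=(\mathbf b,\ f_r\mathbf v),\qquad J'S_P=LS_P+(\mathbf v).$$
Thus $M_P\cong A'/LA'$. The map $A\to A'$ is flat and local, and its closed fibre is a field. So $\operatorname{depth}A/L\ge s-r+1$.

*The grade of $L$.* We have $(IS/\mathfrak a')\otimes_SS/(X)\cong I/\mathfrak a$. Hence $J'+(X)$ and $JS+(X)$ have the same radical. By (2.1), $\operatorname{grade}J'\ge\operatorname{grade}J$. If $\operatorname{grade}J\ge s$, it follows that
$$s\le\operatorname{grade}J'S_P=\operatorname{grade}L+(s-r+1).\qquad∎$$

**Proof of Theorem D.** By Theorems A and B, it suffices to deduce (D) from the regularity of $X$ on $S/J'$. We must show that $\operatorname{depth}H^i(\mathbf f)_{\mathfrak p}\ge s-i$ for all primes $\mathfrak p\supseteq I+J$.

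Localize at $\mathfrak p$, take $\mathbf f$ minimal, and let $r$ and $g$ refer to the localized ideal. Localization cannot increase $\mu(I)$ or decrease the grade. So either $r\le g+1$, or $r=g+2$ and $\operatorname{depth}R/I\ge s-g-1$. Also $\operatorname{depth}R\ge s$.

If $r=g$ or $s\le g+1$, Lemma 2.1 gives the claim. So assume $g+1\le r\le g+2\le s$, and use the notation of Lemma 6.1. It suffices to show that $\operatorname{depth}_AH^i(\mathbf b,f_r)\ge s-i$ for all $i$.

Since $IL\subseteq(\mathbf b)\subseteq IA$ and $\operatorname{grade}L\ge r-1\ge g$, the ideal $(\mathbf b)$ has grade $g$. We use the exact sequences
$$0\to L/(\mathbf b)\to A/(\mathbf b)\to A/L\to0,\qquad0\to A/L\to A/(\mathbf b)\to A/IA\to0.\tag{6.1}$$

*Case $r=g+1$.* Here $\mathbf b$ is a regular sequence, and both $A/(\mathbf b)$ and $A/L$ have depth at least $s-g$. By (6.1), $H^g(\mathbf b,f_r)=L/(\mathbf b)$ has depth at least $s-g$, and $H^{g+1}(\mathbf b,f_r)=A/IA$ has depth at least $s-g-1$.

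*Case $r=g+2$.* Both $A/L$ and $A/IA=H^{g+2}(\mathbf b,f_r)$ have depth at least $s-g-1$. By (6.1), so do $A/(\mathbf b)=C^{g+1}(\mathbf b)$ and $L/(\mathbf b)$. Parts (1) and (2) of Lemma 2.1 then give $\operatorname{depth}H^g(\mathbf b)\ge s-g$.

The ideal $L$ is a $(g+1)$-residual intersection of $IA$. By case 1(a) of Theorem B and (2.4), $I$ kills $H^g(\mathbf b)\cong H_1(\mathbf b)$. So (2.2) gives $H^g(\mathbf b,f_r)\cong H^g(\mathbf b)$ and an exact sequence
$$0\to H^g(\mathbf b)\to H^{g+1}(\mathbf b,f_r)\to L/(\mathbf b)\to0.$$
The required bounds follow. ∎

Lemma 6.1 also gives an obstruction in terms of the analytic spread $\ell(I)$.

**Corollary 6.2.** *Suppose that $I_{\mathfrak p}$ is generated by a regular sequence for every prime $\mathfrak p\ne\mathfrak m$ containing $I$, and that $\ell(I)<\mu(I)\le s$. Then for every $s$-generated ideal $\mathfrak a\subsetneq I$, the sequence $X$ is not regular on $S/J'$.*

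*Proof.* Take $r=\mu(I)$, let $\kappa=R/\mathfrak m$, and define $A$ and $\mathbf b$ as in Lemma 6.1. The special fibre of the blow-up of $I$ is a closed subscheme of $\mathbb P_\kappa^{r-1}$ of dimension less than $r-1$.

The $r-1$ linear forms given by the columns of $V$ vanish at a single point of $\mathbb P^{r-1}_{\kappa(V)}$. This point lies over the generic point of $\mathbb P^{r-1}_\kappa$, so it is not on the special fibre. Hence $(\mathbf b)$ is a reduction of $IA$.

In a local ring, an ideal generated by a regular sequence has no proper reduction, and neither does the unit ideal. So the nonzero module $IA/(\mathbf b)$ has finite length. If $X$ were regular on $S/J'$, Lemma 6.1 would give it positive depth, a contradiction. ∎

**Examples 6.3.** Let $\kappa$ be an infinite field. All polynomial rings below are localized at the origin.

1. In $\kappa[x,y,z,w]$, let $I=(x,y)\cap(z,w)=(xz,xw,yz,yw)$. Here $g=2$ and $\mu(I)=4$. The relation $(xz)(yw)=(xw)(yz)$ gives $\ell(I)<4$. Corollary 6.2 applies with $s=4=g+2$.

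2. In $\kappa[x_0,x_1,x_2,y_0,y_1,y_2]$, let
$$I=I_2\begin{pmatrix}x_0&x_1&y_0&y_1\\x_1&x_2&y_1&y_2\end{pmatrix}.$$
This Cohen–Macaulay prime defines a smooth rational normal scroll. Here $g=3$ and $\mu(I)=6$. The Plücker relation gives $\ell(I)<6$. Corollary 6.2 applies with $s=6=g+3$.

In both examples $s=\dim R$ and $I$ is a complete intersection on the punctured spectrum. So $s$ general forms in $I$ of any fixed degree at least $3$ define an $s$-residual intersection. Yet the generic residual deforms *no* $s$-residual intersection of $I$. Adjoining new variables to both $R$ and $I$ gives such examples for every larger $g$.

Using a different regular sequence in place of $X$ does not help. Since $R/J$ is Artinian, any such deformation would make $S/J'$ Cohen–Macaulay of dimension $rs$. The system of parameters $X$ would then be regular on it.
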